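# A separable C\*-algebra has a completely bounded basis if and only if it is nuclear

Claude

*Autonomous unpublished manuscript*

**Abstract.** Junge, Nielsen, Ruan and Xu proved that every separable nuclear C\*-algebra has a completely bounded Schauder basis. We prove the converse. In particular, the reduced C\*-algebra of a countable group has such a basis exactly when the group is amenable. This answers negatively two questions of Liu and Ruan. We also prove that a von Neumann algebra whose predual has such a basis is injective. In contrast, $C_r^*(\mathbb F_2)$ does have an ordinary Schauder basis.

## 1. Introduction

A *cb-basis* of an operator space is a Schauder basis whose partial sum projections have uniformly bounded cb-norms. A space with a cb-basis has the completely bounded approximation property (CBAP). The best previous results are the following.

* Junge, Nielsen, Ruan and Xu [JNRX] constructed cb-bases in all separable nuclear C\*-algebras.
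* Away from the endpoints, amenability is unnecessary. For $1<p<\infty$, the space $L_p(L\Gamma)$ has a cb-basis for free groups and many other nonamenable groups $\Gamma$ [JNRX, JR].
* Liu and Ruan [LR] proved that a separable operator space has the CBAP if and only if it is completely isomorphic to a completely complemented subspace of a space with a cb-basis.
* There are operator spaces with the CBAP and no cb-basis. Guillot and Cutrona [GC] recently found a Hilbertian one.

Liu and Ruan [LR, Introduction] asked whether every separable *C\*-algebra* with the CBAP has a cb-basis, and in particular whether $C_r^*(\Gamma)$ has one when $\Gamma$ is weakly amenable. We determine exactly which C\*-algebras have a cb-basis.

**Theorem 1.**

1. Suppose that the identity of a C\*-algebra $\mathcal A$ is a point-norm limit of finite-rank idempotents with uniformly bounded cb-norms. Then $\mathcal A$ is nuclear.
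2. Suppose that the identity of a von Neumann algebra $M$ is a point-weak\* limit of normal finite-rank idempotents with uniformly bounded cb-norms. Then $M$ is injective.

Together with [JNRX], this shows that **a separable C\*-algebra has a cb-basis if and only if it is nuclear**. If $\Gamma$ is nonamenable, then neither $C_r^*(\Gamma)$ nor the Fourier algebra $A(\Gamma)$ has a cb-basis, or even a completely bounded finite-dimensional decomposition. Since $\mathbb F_2$ is weakly amenable [DH], both questions have negative answers.

The obstruction disappears at the Banach space level. We prove the following complement by classical methods.

**Theorem 2.** Every separable QWEP C\*-algebra with the metric approximation property has a Schauder basis.

This applies to $C_r^*(\mathbb F_2)$ by [H1, K]. So that algebra has a Schauder basis but no cb-basis.

**Method.** Potapov and Sukochev [PS] construct Haar bases in preduals of hyperfinite factors. They use a tower of matrix algebras with nontracial densities, the martingale differences along the tower, and the analytic family obtained from complex powers of the densities. Similar objects appear in our proof of Theorem 1. From a single idempotent we extract a finite tower with densities. One of its martingale differences must be small, and at that level the tower can be lengthened. In a noninjective algebra, repeating this operation contradicts finite rank. One step in the proof of Theorem 2 follows them in concatenating blocks of matrix units in shell order.

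We also borrow the idea of a change of density from Weis [W]. Our normal form is a deformation of the canonical form of a matrix product state [V].

## 2. Tests

For a finite family $(b_s)$ of operators, possibly rectangular matrices, put
$$o(b)=\Big\|\sum_s b_s\otimes\overline{b_s}\Big\|_{\min}^{1/2}.$$
The following rules are standard:
$$o((ab_sa'))\le\|a\|\,o(b)\,\|a'\|,\qquad o((b_s^*))=o(b),$$
$$o((b_sb'_t)_{s,t})\le o(b)\,o(b'),\qquad o((Tb_s))\le\|T\|_{cb}\,o(b).$$

A *tensor of length $m$* over a C\*-algebra is a family $z=(z_w)$ indexed by a product $I_1\times\dots\times I_m$ of finite sets. Maps act on tensors entrywise. For $0\le k\le m$, the *flattening at cut $k$* is the matrix
$$z^{(k)}=[z_{uv}],\qquad u\in I_1\times\dots\times I_k,\quad v\in I_{k+1}\times\dots\times I_m.$$
Put $\|z\|_{(k)}=\|z^{(k)}\|$, and let $\|\cdot\|_{(k)}^*$ be the dual norm. For $1\le k\le m$, put
$$o_k(z)=o\big(([z_{usv}]_{u,v})_{s\in I_k}\big).$$

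**Definition.** An *$(m,q,\gamma)$-test* for a map $T$ consists of a tensor $z$ of length $m$, a linear functional $f$ on tensors of that shape, and weights $r_0,\dots,r_m>0$, such that for all $k$
$$\|z\|_{(k)}\le r_k,\qquad \|f\|^*_{(k)}\le r_k^{-1},\qquad o_k(z)\le\gamma\sqrt{r_{k-1}r_k},\qquad |f(Tz)|\ge q.$$
Over a von Neumann algebra, $f$ is required to be normal.

An $(m,q,\gamma)$-test for $\alpha T\beta$ gives an $(m,q/(\|\alpha\|_{cb}\|\beta\|_{cb}),\gamma)$-test for $T$. In the von Neumann case we need $\alpha$ to be normal.

By a *tracial algebra* we mean a von Neumann algebra with a faithful normal finite trace $\tau$. We extend $\tau$ to matrices without normalization, and put $\langle z,y\rangle=\sum_w\tau(y_w^*z_w)$. We write $\|y\|^*_{(k)}$ for the dual norm of $\langle\cdot,y\rangle$. It equals the trace norm $\|y^{(k)}\|_1$.

**Theorem 3.** For every $C\ge1$ there is $m$ with the following property. For every $q>0$ there is $\gamma>0$ such that no normal finite-rank idempotent of cb-norm at most $C$ on a von Neumann algebra has an $(m,q,\gamma)$-test.

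The main work is in the next proposition. Logarithms are to base 2.

**Proposition 4.** For every $C\ge1$ there is $m_0$ such that for every $m\ge m_0$ there is $B=B(C,m)$ with the following property. Let $P$ be a normal idempotent on a tracial algebra $M$, with $\|P\|_{cb}\le C$. Suppose that $P$ has an $(m,1/R,\gamma)$-test, where $R\ge4$. Then $P$ has

* (a) an $(m,(\log R)^{-B},R^B\gamma)$-test;
* (b) an $(m+2,R^{-B},R^B\gamma)$-test;
* (c) an $(m/2,R^{-B},R^B\gamma^2)$-test, if $m$ is even.

We will use Haagerup's reduction theorem [HJX, Section 2]. It says that a σ-finite von Neumann algebra is the range of a normal conditional expectation $\Phi$ on its modular crossed product $\mathcal R$ by the discrete group of dyadic rationals. Moreover, there are normal conditional expectations $\Phi_n$ from $\mathcal R$ onto tracial subalgebras $\mathcal R_n$, with $\Phi_n\to\mathrm{id}$ point-weak\*.

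**Proof of Theorem 3 from Proposition 4.** First let $M$ be tracial. Write $P=\sum_i\varphi_i(\cdot)a_i$ as a finite sum. We claim that every $(m,q,\gamma)$-test for $P$ satisfies
$$q\le\gamma\sum_i\|\varphi_i\|\|a_i\|.\tag{1}$$
Write $f=(f_w)$, and consider the scalar tensors $z'=(\varphi_i(z_w))$ and $y'=(f_w(a_i))$. In Schatten norms,
$$\|z'^{(1)}\|_4=o_1(z')\le\|\varphi_i\|\gamma\sqrt{r_0r_1},\qquad \|y'^{(1)}\|_{4/3}\le\big(\|y'^{(1)}\|_2\|y'^{(1)}\|_1\big)^{1/2}\le\frac{\|a_i\|}{\sqrt{r_0r_1}}.$$
Hölder's inequality gives (1).

Fix an even $m\ge m_0$. Apply (b) $m/2$ times, then (c), then (a). This turns an $(m,1/R,\gamma)$-test into an $(m,(\log R)^{-B'},R^{B'}\gamma^2)$-test, where $B'$ depends only on $C$ and $m$.

Choose $R\ge\max(4,1/q)$ with $(\log R)^{B'}\le R$, and put $\gamma=R^{-B'}/2$. An $(m,q,\gamma)$-test would then give $(m,1/R,2^{-j}\gamma)$-tests for all $j$. This contradicts (1).

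Now let $M$ be arbitrary, and put $E=P(M)$. Choose a σ-finite projection $p$ with $P(a)=P(pap)$ for all $a$, and apply the reduction theorem to $pMp$. Let $\alpha_n:E\to\mathcal R_n$ be given by $\alpha_n(a)=\Phi_n(pap)$. Then $P\Phi\alpha_n\to\mathrm{id}_E$ in cb-norm, because $E$ is finite-dimensional.

For large $n$ there is therefore a normal map $\beta:\mathcal R_n\to E$ with $\beta\alpha_n=\mathrm{id}_E$ and $\|\beta\|_{cb}\le2C$. The idempotent $P'=\alpha_n\beta$ satisfies $P=\beta P'\alpha_nP$. So it suffices to apply the tracial case with $2C$ and $q/(2C^2)$. ∎

## 3. From an idempotent to a tower

In Sections 3 and 4 we fix $P$ and a test $(z,f,(r_k))$ as in Proposition 4. We use two conventions.

* $K$ denotes a constant depending **only on $C$**.
* $Q$ denotes a quantity of the form $R^{B(C,m)}$.

Both may increase from line to line. Put
$$\theta=\frac1{2m+2},\qquad c=(\theta,\dots,\theta)\in\mathbb R^{m+1},\qquad b=2c.$$
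Thus $b$ is the average of the unit vectors $\mathbf e_0,\dots,\mathbf e_m$.

A *tower* over a tracial algebra $N$ consists of:

* nonzero projections $p_k\in M_{n_k}(N)$ for $0\le k\le m$, where $n_0=1$;
* operators $\Lambda_k$ with $Q^{-1}p_k\le\Lambda_k\le Qp_k$, and the densities $\omega_k=r_k^2\Lambda_k^2$;
* rectangular matrices $A^k_s=p_{k-1}A_s^kp_k$ over $N$, for $s\in I_k$, and a column $\xi$ over $N$.

These must satisfy
$$\sum_sA_s^{k*}A^k_s=p_k,\qquad \sum_sA^k_s\omega_kA_s^{k*}=\omega_{k-1},\qquad \xi\xi^*=\omega_m,\qquad o(A^k)\le Q\gamma\sqrt{r_{k-1}/r_k}.\tag{2}$$
The number $\lambda=\tau(\omega_k)$ is then independent of $k$. For $\zeta\in\mathbb C^{m+1}$, define
$$x(\zeta)_w=\Lambda_0^{\zeta_0}A^1_{w_1}\Lambda_1^{\zeta_1}\cdots A^m_{w_m}\Lambda_m^{\zeta_m}\xi .$$
All powers and inverses are taken in the corners determined by the $p_k$.

If $\zeta_j$ is imaginary for all $j\ne k$, then (2) gives $x(\zeta)^{(k)}=U\Lambda_k^{\zeta_k}\Xi$, where $U^*U=p_k$ and $\Xi\Xi^*=\omega_k$. Hence, for real $t$,
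$$\|x(it)\|_2^2=\lambda,\qquad \|x(-\mathbf e_k+it)\|_{(k)}=r_k,\qquad \|x(\mathbf e_k+it)\|^*_{(k)}=\lambda/r_k.\tag{3}$$
Summing successively over $w_1,w_2,\dots$ also gives $\langle x(-\zeta),x(\bar\zeta)\rangle=\lambda$.

**Proposition 5.** There is $\kappa>0$, depending only on $C$, for which the following holds. There are a tower over a tracial algebra $N$ and normal maps $\alpha:M\to N$, $\beta:N\to M$, with $\|\alpha\|_{cb}\le1$ and $\|\beta\|_{cb}\le2$, such that the function
$$F(\zeta)=\lambda^{-1}\langle Tx(-\zeta),x(\bar\zeta)\rangle,\qquad T=\alpha P\beta,$$
satisfies $|F(b+it)|\ge\kappa$ for some $t\in\mathbb R^{m+1}$.

The point is that $\kappa$ does not depend on $m$ or $R$.

To begin the proof, replace $z$ by $Pz/C$. The upper bounds in the test still hold, and now $Pz=z$ and $|f(z)|\ge1/(CR)$. Put $\eta=1/(K_1R)$, where $K_1=K_1(C)$ is large and will be fixed in Step 4.

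### Step 1. A Hilbert norm

Normalize $\tau(1)=1$. Write $f(a)=\sum_w\tau(y_w^*a_w)$ with $y_w\in L_1(M)$. Put
$$D'_0=r_m^{-1}\Big(\sum_w y_w^*y_w\Big)^{1/2}+r_m^{-2}1.$$
Then $\tau(D_0')\le2r_m^{-2}$. Polar decomposition of the column $(y_w)$ and Cauchy–Schwarz give $|f(a)|\le\|aD_0'^{1/2}\|_2$.

On $L_2(M)$, write $P(a)=V^*\pi(a)W$, where $\pi$ is a normal representation, $\|V\|\le1$ and $\|W\|\le C$. Recursively, let $D'_{j+1}$ be the density of the normal positive functional
$$a\mapsto C^{-2}\langle\pi(a)WD_j'^{1/2},WD_j'^{1/2}\rangle .$$
Then $\tau(D'_{j+1})\le\tau(D'_j)$ and $\|P(a)D_j'^{1/2}\|_2\le C\|aD_{j+1}'^{1/2}\|_2$.

Let $D'$ be $\sum_j2^{-j}D'_j$ with its spectrum rounded up to powers of 2. The same construction for $a\mapsto P(a^*)^*$ and the row $(y_w)$ gives a density $D$. These densities satisfy $\tau(D)\le Kr_0^{-2}$ and $\tau(D')\le Kr_m^{-2}$. With respect to each of the Hilbert norms $\|D^{1/2}a\|_2$ and $\|aD'^{1/2}\|_2$, the map $P$, the functional $f$ and the tensor $z$ therefore have norm at most $K$.

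Write the spectral decompositions as $D=\sum_i2^id_i$ and $D'=\sum_j2^jd'_j$. By Stein–Weiss interpolation of weighted $\ell_2$-sums, the same bounds hold for the norm
$$|a|^2=\sum_{i,j}2^{(i+j)/2}\|d_iad_j'\|_2^2 .$$

We next make the densities boundedly invertible. For an integer $L\ge1$ and $n\in\mathbb Z$, put
$$e_n=\sum_{n\le i<n+L}d_i,\qquad e'_n=\sum_{n-L\le j<n+2L}d'_j,\qquad s_n=e_n\vee e'_n .$$
Let $N=\bigoplus_ns_nMs_n$, with the finite trace $L^{-1}\sum_n2^n\tau$. Define normal maps
$$\alpha(a)=(e_nae_n')_n,\qquad \beta((a_n))=L^{-1}\sum_ne_na_ne_n'.$$
Since $\sum e_n=L$ and $\sum e_n'=3L$, their cb-norms are at most $1$ and $\sqrt3$. The map $\beta\alpha$ multiplies the block $d_iad'_j$ by a number in $[0,1]$, and this number is 1 when $|i-j|\le L$. Consequently
$$|z-\beta\alpha z|^2\le2^{-L/2}\big(\|D^{1/2}z\|_2^2+\|zD'^{1/2}\|_2^2\big)\le K2^{-L/2}.$$

Define $h\in N$ by $h_n=(2^{-n}D)^{1/4}e_n+s_n-e_n$, and define $h'$ in the same way from $D'$ and $e_n'$. On $N$, put $|a|=\|hah'\|_2$. For the two Hilbert norms denoted $|\cdot|$, the map $\beta$ is the adjoint of $\alpha$. The description of $\beta\alpha$ shows that both are contractions.

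Put $T=\alpha P\beta$. Since $Pz=z$, we have $T\alpha z-\alpha z=\alpha P(\beta\alpha z-z)$. From now on write $z$ for $\alpha z$ and $f$ for $f\circ\beta$. For tensors over $N$, define the geometric mean
$$G(a)=|a|^{1/2}\prod_{k=0}^m\big(\|a\|_{(k)}/r_k\big)^\theta .$$
Choose $L$ of order $\log(1/\eta)$. Then $h^{\pm1}$ and $h'^{\pm1}$ have norm at most $Q$, and
$$|Ta|\le K|a|,\qquad |f(a)|\le K\min\big(|a|,\ \min_k\|a\|_{(k)}/r_k\big),\tag{4}$$
$$\|z\|_2\le Q,\qquad |f(z)|\ge\frac1{2CR},\qquad G(Tz-z)\le\eta.\tag{5}$$
The bounds on $\|z\|_{(k)}$ and $o_k(z)$ are unchanged. Note also that $|f(a)|\le KG(a)$ and $G(Ta-a)\le KG(a)$.

### Step 2. Removing small singular values

To *truncate at cut $k$ and level $\varepsilon$* is to remove the part of $z^{(k)}$ with singular values in $(0,\varepsilon r_k]$. Both the retained part and the removed part have the form $ez^{(k)}=z^{(k)}e'$, with projections $e,e'$. This is a left multiplication at later cuts and a right multiplication at earlier cuts. So, for either part, none of the quantities $\|z\|_2$, $\|z\|_{(j)}$, $o_j(z)$, $\operatorname{rank}z^{(j)}$ increases. Here rank means the trace of the support.

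First truncate once at each cut, at level $\varepsilon$. The removed tensors $a_0,\dots,a_m$ satisfy $G(a_k)\le Q\varepsilon^\theta$. Afterwards the rank at cut $k$ is at most $Q/(\varepsilon r_k)^2$.

Next truncate at level $\varepsilon^4$, cycling through the cuts indefinitely. The ranks removed at cut $k$ sum to at most $Q/(\varepsilon r_k)^2$. Hence the pieces removed there have total $\|\cdot\|^*_{(k)}$-norm at most $Q\varepsilon^2/r_k$. The process therefore converges entrywise in $L_1$. Being bounded, it converges also in $L_2$ and strongly, to a tensor $\tilde z$.

Let $a_{m+1}$ be the total removed in this second stage. Then $\|a_{m+1}\|_{(k)}\le2r_k$. Pairing $a_{m+1}$ with the removed pieces gives $\|a_{m+1}\|_2^2\le Q\varepsilon^2$, so $G(a_{m+1})\le Q\varepsilon^{1/2}$.

So far $Q$ is independent of $\varepsilon$. Taking $\varepsilon$ to be a sufficiently large negative power of $R$, with exponent depending only on $C$ and $m$, we obtain
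$$z=\tilde z+\sum_{j=0}^{m+1}a_j,\qquad \sum_jG(a_j)\le\eta.\tag{6}$$

The bounds on $o_k$ pass to the strong limit. For each $k$, the singular values at cut $k$ lie in $\{0\}\cup[\varepsilon^4r_k,r_k]$ along a subsequence. Spectral distributions converge under bounded $L_2$-convergence, so the same holds for $\tilde z^{(k)}$. Also $|f(\tilde z)|\ge1/(4CR)$ if $K_1$ is large.

Put $x=h^{1/2}\tilde zh'^{1/2}$. Then $x\ne0$, the nonzero singular values of $x^{(k)}$ lie in $[r_k/Q,Qr_k]$, and $o_k(x)\le Q\gamma\sqrt{r_{k-1}r_k}$.

### Step 3. The normal form

We construct a tower with $x=x(-c)$, over a tracial ultrapower of $N$.

Let $\rho_k=x^{(k)}x^{(k)*}$, and let $p_k$ be its support. Choose $\delta=1/Q$ so that $\delta r_k^2p_k\le\rho_k\le\delta^{-1}r_k^2p_k$ for all $k$. For $s\in I_k$, put
$$E_s^k=[x_{usv}]_{u,v}\;x^{(k)*}\rho_k^{-1}.$$
These are the block rows of $p_k$. They satisfy $E_s^k=p_{k-1}E_s^kp_k$ and $E_s^kx^{(k)}=[x_{usv}]_{u,v}$. It follows that
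$$\sum_sE_s^{k*}E_s^k=p_k,\qquad \sum_sE_s^k\rho_kE_s^{k*}=\rho_{k-1},\qquad x_w=E^1_{w_1}\cdots E^m_{w_m}x^{(m)},$$
and that $o(E^k)\le Q\gamma\sqrt{r_{k-1}/r_k}$.

For operators $g_k$ with $\delta p_k\le g_k\le\delta^{-1}p_k$, define positive operators $S_k$ by
$$S_0=p_0,\qquad S_k^2=\sum_sE_s^{k*}S_{k-1}g_{k-1}S_{k-1}E_s^k .$$
Then $\delta^kp_k\le S_k^2\le\delta^{-k}p_k$. Consider
$$J(g)=\tau(\rho_mS_mg_mS_m)-\theta\sum_{k=0}^mr_k^2\,\tau(g_k^{2m+2}).$$

A maximizing sequence over $N$ defines a maximizer over the tracial ultrapower, because admissible tuples lift to admissible sequences and $J$ commutes with ultralimits. Replace $N$ by this ultrapower. Extend $\beta$, $T$ and $f$ by composing with the trace-preserving expectation onto the original algebra. All earlier estimates persist. Fix a maximizer $g$.

Hold $g_{k+1},\dots,g_m$ fixed, and regard the first term of $J$ as a function of the intermediate variable $S_kg_kS_k$. We show by downward induction on $k$ that its derivative is $\tau(X_k\,\cdot)$, where
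$$\delta^{m-k}\rho_k\le X_k\le\delta^{k-m}\rho_k,\tag{7}$$
and that
$$H_k:=S_kX_kS_k=r_k^2g_k^{2m+1}.\tag{8}$$
For $k=m$, (7) holds with $X_m=\rho_m$.

Assume (7) for $k$. Then $\delta^{m+1}p_k\le H_k/r_k^2\le\delta^{-m-1}p_k$, so $g'=(H_k/r_k^2)^{1/(2m+1)}$ is admissible. Differentiating $J$ along the segment from $g_k$ to $g'$ gives
$$\tau\big((g'^{\,2m+1}-g_k^{2m+1})(g'-g_k)\big)\le0 .$$
The left side equals $\int(s^{2m+1}-t^{2m+1})(s-t)\,d\mu(s,t)$, where $\mu$ is the positive measure with $\mu(U\times U')=\tau(1_U(g')1_{U'}(g_k))$. So $\mu$ is carried by the diagonal, and $\|g'-g_k\|_2=0$. This proves (8).

Put $\omega_k=g_kH_k=H_kg_k=r_k^2g_k^{2m+2}$. A variation $\dot S$ of $S_k$ changes $\tau(X_kS_kg_kS_k)$, to first order, by
$$\tau\big(\dot S(\omega_kS_k^{-1}+S_k^{-1}\omega_k)\big)=\tau\big(S_k^{-1}\omega_kS_k^{-1}(S_k\dot S+\dot SS_k)\big).$$
Since $S_k\dot S+\dot SS_k$ is the variation of $S_k^2$, the chain rule gives
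$$X_{k-1}=\sum_sE_s^kS_k^{-1}\omega_kS_k^{-1}E_s^{k*}.\tag{9}$$
As $\delta H_k\le\omega_k\le\delta^{-1}H_k$, this implies (7) for $k-1$.

Now set
$$\Lambda_k=g_k^{m+1},\qquad A_s^k=g_{k-1}^{1/2}S_{k-1}E_s^kS_k^{-1},\qquad \xi=g_m^{1/2}S_mx^{(m)}.$$
The definition of $S_k$, together with (8), (9) and the bound on $o(E^k)$, gives (2). Since $\Lambda_k^{-\theta}=g_k^{-1/2}$, the product defining $x(-c)$ telescopes to $x$.

### Step 4. Interpolation

We use the three lines theorem in the following form. If $\varphi$ is entire on $\mathbb C^{m+1}$ and bounded whenever the real part is bounded, then $u\mapsto\log\sup_t|\varphi(u+it)|$ is convex.

Put $\sigma=1-\sum_k\zeta_k$, and
$$Z(\zeta)=h^{-\sigma}x(-\zeta)h'^{-\sigma},\qquad Y(\zeta)=h^{\bar\sigma}x(\bar\zeta)h'^{\bar\sigma}.$$
Then $Z(c)=\tilde z$ and $\langle Z(\zeta),Y(\zeta)\rangle=\lambda$. By (3), for every tensor $a$:

* if $\operatorname{Re}\zeta=0$, then $|Z(\zeta)|=\lambda^{1/2}$ and $|\langle a,Y(\zeta)\rangle|\le\lambda^{1/2}|a|$;
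* if $\operatorname{Re}\zeta=\mathbf e_k$, then $\|Z(\zeta)\|_{(k)}=r_k$ and $|\langle a,Y(\zeta)\rangle|\le\lambda\|a\|_{(k)}/r_k$.

Since $c=\frac12\cdot0+\theta\sum_k\mathbf e_k$, convexity and (4) give
$$\frac1{4CR}\le|f(\tilde z)|\le K\lambda^{1/4},\qquad |\langle a,Y(c)\rangle|\le\lambda^{3/4}G(a).$$
Apply the second estimate to each term of $T\tilde z-\tilde z=(Tz-z)-\sum_j(Ta_j-a_j)$. By (5) and (6),
$$\big|\lambda^{-1}\langle T\tilde z,Y(c)\rangle-1\big|\le K\eta\lambda^{-1/4}\le K\eta R .$$
These constants $K$ do not depend on $K_1$. Fix $K_1$ so that the right side is at most $1/2$.

The function $\lambda^{-1}\langle TZ(\zeta),Y(\zeta)\rangle$ has modulus at least $1/2$ at $c$, and at most $K$ on $\operatorname{Re}\zeta=0$. By convexity, its modulus is at least $\kappa:=1/(5K)$ at some point $b+it$. At that point $\sigma$ is imaginary, so $h^{\pm\sigma}$ and $h'^{\pm\sigma}$ are unitaries. Absorbing these fixed unitaries into $\alpha$ and $\beta$ proves Proposition 5. ∎

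## 4. Proof of Proposition 4

It suffices to construct the tests for $T$, which has cb-norm at most $2C$.

A *link from $i$ to $j$ with gap $\gamma'$* is a finite family $a_s=p_ia_sp_j$ such that
$$\Big\|\sum a_s^*a_s\Big\|^{1/2}\le Q,\qquad \Big\|\sum a_sa_s^*\Big\|^{1/2}\le Q\frac{r_i}{r_j},\qquad o(a)\le Q\gamma'\sqrt{r_i/r_j}.$$
By (2), $A^k$ is a link from $k-1$ to $k$ with gap $\gamma$. Links have the following properties.

* They are stable under multiplication, on either side, by elements of norm at most $Q$ in the corresponding corners.
* If $(a_s)$ is a link from $i$ to $j$, then $((r_j/r_i)a_s^*)$ is a link from $j$ to $i$ with the same gap.
* The product $(a_sa'_t)_{s,t}$ of consecutive links is a link, and the gaps multiply.

Consider links $a^1,\dots,a^\ell$ with gap $\gamma'$ along a path $0=k_0,k_1,\dots,k_\ell=m$, where $\ell\le m+2$. The tensor $y_w=a^1_{w_1}\cdots a^\ell_{w_\ell}\xi$ satisfies
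$$\|y\|_{(j)}\le Qr_{k_j},\qquad \|y\|_{(j)}^*\le Q\lambda/r_{k_j},\qquad o_j(y)\le Q\gamma'\sqrt{r_{k_{j-1}}r_{k_j}}.\tag{10}$$
The first and third estimates follow by factoring out the column of prefixes and the row of suffixes. The second follows from the first, since $\operatorname{rank}y^{(j)}\le\tau(p_{k_j})\le Q\lambda/r_{k_j}^2$.

Thus any two tensors $z',y'$ of this form, along the same path and with $|\langle Tz',y'\rangle|\ge\kappa\lambda/4$, give an $(\ell,1/Q,Q\gamma')$-test.

### Proof of (c)

Take $z'=x(-b-it)$ and $y'=x(b-it)$, with $t$ from Proposition 5. Group their links in consecutive pairs. The resulting links have gap $\gamma^2$. ∎

### Proof of (a)

For $n\in\mathbb Z^{m+1}$, define $x_n(\zeta)$ by inserting the projection $1_{[2^{n_k},2^{n_k+1})}(\Lambda_k)$ beside $\Lambda_k^{\zeta_k}$, for each $k$. Each coordinate has $O(\log Q)$ relevant values. By Proposition 5 and the pigeonhole principle, there are $n,n'$ such that $z'=x_n(-b-it)$ and $y'=\lambda^{-1}x_{n'}(b-it)$ satisfy
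$$q':=|\langle Tz',y'\rangle|\ge(\log R)^{-B}.$$

Suppose that contractions commuting with the densities $\omega_j$ are inserted in the tower. Then the column of prefixes at cut $k$ remains a contraction, and the row $\Xi$ of suffixes satisfies $\Xi\Xi^*\le\omega_k$. Write $\bar n$ for the average of the coordinates of $n$. Using $\tau(\Lambda_k^2)=\lambda/r_k^2$, we get
$$\|z'\|_{(k)}\le u_k:=2r_k2^{n_k-\bar n},\qquad \|y'\|^*_{(k)}\le v_k:=2r_k^{-1}2^{\bar n'-n_k'}.$$

We have $\prod_ku_kv_k=4^{m+1}$, and $u_kv_k\ge q'/(2C)$ for every $k$. Hence
$$\Delta:=\max_ku_kv_k\le4^{m+1}(2C/q')^m .$$
Also $u_k\ge r_k/Q$, so (10) gives $o_k(z')\le Q\gamma\sqrt{u_{k-1}u_k}$. The tensor $z'$, the functional $\langle\cdot,y'\rangle/\Delta$ and the weights $u_k$ form an $(m,q'/\Delta,Q\gamma)$-test. This proves (a), after increasing $B$. ∎

### Proof of (b)

**From the barycentre to the vertices.** Put
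$$\mu=\sup_t|F(b+it)|\ge\kappa,\qquad \nu=\sup_{t\in\mathbb R^{m+1},\ t'\in\mathbb R}\ \prod_{k=0}^m\big|F\big((1+it')\mathbf e_k+it\big)\big|.$$
We claim that $\nu\ge\mu^{m+1}$. Consider
$$\varphi_t(u)=\prod_{k=0}^mF\big(b+it+u(\mathbf e_k-b)\big).$$
Its modulus is at most $\mu^{m+1}$ on $\operatorname{Re}u=0$, and at most $\nu$ on $\operatorname{Re}u=1$. Since $\sum_k(\mathbf e_k-b)=0$, we have $\varphi_t'(0)=0$. By Cauchy's estimates, $\varphi_t''$ is bounded on $[0,1]$ uniformly in $t$. Apply the three lines theorem and take the supremum over $t$:
$$\mu^{m+1}-O(u^2)\le\mu^{(m+1)(1-u)}\nu^u\qquad(0<u<1).$$
Letting $u\downarrow0$ proves the claim.

By the arithmetic-geometric mean inequality, we can fix $t,t'$ such that the numbers $F_k=F((1+it')\mathbf e_k+it)$ satisfy $\sum_{k=0}^m|F_k|\ge(m+1)\kappa/2$. By (3), $|F_m|\le2C$. Therefore
$$\sum_{k<m}|F_k|\ge(m+1)\kappa/2-2C.\tag{11}$$

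Replace each $A^j_s$ by $A_s^j\Lambda_j^{-it_j}$. This preserves (2). For a prefix $u$ and a suffix $v$ at cut $k$, put
$$A_u=\Lambda_0^{-it_0}A^1_{u_1}\cdots A^k_{u_k},\qquad \xi_v=A^{k+1}_{v_{k+1}}\cdots A^m_{v_m}\xi,$$
$$\chi_v=\Lambda_k^{-1-it'}\xi_v,\qquad \chi'_v=\Lambda_k^{1-it'}\xi_v .$$
Then $\sum_v\xi_v\xi_v^*=\omega_k$, $\sum_v\chi_v\chi_v^*=r_k^2p_k$, and
$$\lambda F_k=\sum_{u,v}\langle T(A_u\chi_v),A_u\chi_v'\rangle.$$

**The martingale.** On $L_2(N)$, write $T(a)=V^*\pi(a)W$, where $\pi$ is a representation and $\|V\|\|W\|\le2C$. Define
$$V_k=\sum_{u\in I_1\times\dots\times I_k}\pi(A_u)^*VA_u .$$
For columns $\chi,\chi'\in M_{n_k,1}(N)$ and $g\in N$, we have
$$\langle\pi(\chi)Wg,V_k\chi'\rangle=\sum_u\langle T(A_u\chi),A_u\chi'g^*\rangle.\tag{12}$$

Put $\mathcal E_k=\sum_v\|V_k\xi_v\|^2$, where $v$ runs over the suffixes at cut $k$. Then $\mathcal E_0\le\|V\|^2\lambda$.

Fix $k<m$ and write $A_s=A_s^{k+1}$. We have $V_{k+1}=\sum_s\pi(A_s)^*V_kA_s$ and $\xi_{sv'}=A_s\xi_{v'}$. The column $(\pi(A_s))_s$ is a partial isometry. So Pythagoras' theorem gives
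$$\sum_{s,v'}\|V_k\xi_{sv'}-\pi(A_s)V_{k+1}\xi_{v'}\|^2=\mathcal E_k-\mathcal E_{k+1}.\tag{13}$$

For suffixes $w,v$ at cut $k$, define $g_{w,v}\in N$ and vectors $\psi_w$ by
$$g_{w,v}^*=\xi_w^*\omega_k^{-1}\chi_v',\qquad \psi_w=\sum_v\pi(\chi_v)Wg_{w,v}.$$
Then
$$\sum_w\xi_wg_{w,v}^*=\chi_v',\qquad \sum_{w,v}\|g_{w,v}\|_2^2=\tau(\Lambda_k^2)=\lambda/r_k^2 .$$
The row $(\chi_v)$ has norm $r_k$, so $\sum_w\|\psi_w\|^2\le\|W\|^2\lambda$. By (12),
$$\lambda F_k=\sum_w\langle\psi_w,V_k\xi_w\rangle .$$

In this sum write $w=s'v'$, and replace $V_k\xi_{s'v'}$ by $\pi(A_{s'})V_{k+1}\xi_{v'}$. Call the result $\lambda F'_k$. By (13) and Cauchy–Schwarz,
$$\sum_{k<m}|F_k-F_k'|\le\|W\|\sum_{k<m}\sqrt{(\mathcal E_k-\mathcal E_{k+1})/\lambda}\le2C\sqrt m .$$
Recall that $\kappa$ depends only on $C$. By (11), for $m\ge m_0(C)$ there is $k<m$ with $|F_k'|\ge\kappa/4$.

**The longer test.** Apply (12) at level $k+1$, and use $\sum_{v'}\xi_{v'}\xi_{v'}^*=\omega_{k+1}$. This gives $\lambda F_k'=\langle Tz',y'\rangle$, where
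$$z'_{uss'v}=A_uA_s\Big(\frac{r_{k+1}}{r_k}A_{s'}^*\Big)\chi_v,\qquad y'_{uss'v}=A_uA_s\Big(\frac{r_{k+1}}{r_k}\Lambda_{k+1}^2A_{s'}^*\Lambda_k^{-2}\Big)\chi_v' .$$
Both tensors are products of links with gap $\gamma$ along the path
$$0,\dots,k,\ k+1,\ k,\ k+1,\dots,m,$$
which has $m+2$ steps. By (10), they give an $(m+2,1/Q,Q\gamma)$-test. ∎

This completes the proofs of Proposition 4 and Theorem 3.

## 5. Proof of Theorem 1

**Lemma 6.** Let $M$ be a noninjective von Neumann algebra. For every $m$ and $\gamma>0$ there is $n$ such that the identity of $M_n(M)$ has an $(m,3/4,\gamma)$-test.

*Proof.* First let $M$ be tracial. Haagerup's characterization of finite injective algebras [H2, Lemma 2.2] provides a nonzero central summand and unitaries $u_1,\dots,u_d$ in it with $\|\sum u_s\otimes\bar u_s\|_{\min}<d$. Replacing this family by all its products of a large fixed length, we may assume that $o((d^{-1/2}u_s))\le\gamma$.

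Normalize the trace of the summand, and put
$$z_w=d^{-m/2}u_{w_1}\cdots u_{w_m},\qquad f=\langle\cdot,z\rangle,\qquad r_k=1.$$
Each flattening is an isometric column times a coisometric row. Its operator norm and its trace norm are therefore both 1. So this is an $(m,1,\gamma)$-test for the identity.

In general, some σ-finite corner $pMp$ is noninjective, since the σ-finite projections increase to 1. Its crossed product $\mathcal R$ in the reduction theorem is then noninjective, and hence so is some $\mathcal R_j$. By the tracial case, $\mathrm{id}_{\mathcal R}$ has an $(m,1,\gamma)$-test.

The dyadic rationals form an amenable group. The usual Følner maps therefore approximate $\mathrm{id}_{\mathcal R}$ point-weak\* by compositions $\mathcal R\to M_n(pMp)\to\mathcal R$ of normal unital completely positive maps. One such composition has an $(m,3/4,\gamma)$-test, and it factors through $M_n(M)$ by normal complete contractions. ∎

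**Proof of Theorem 1(2).** Let $C$ bound the cb-norms of the idempotents $P_i$. Take $m$ and $\gamma$ from Theorem 3 with $q=1/2$. If $M$ is not injective, the test in Lemma 6 is an $(m,1/2,\gamma)$-test for $\mathrm{id}_{M_n}\otimes P_i$ when $i$ is large. This contradicts Theorem 3. ∎

**Proof of Theorem 1(1).** Choose $m$ and $\gamma$ in the same way. If $\mathcal A$ is not nuclear, then $\mathcal A^{**}$ is not injective [BO, Chapter 9]. Lemma 6 gives a test $(z,f,(r_k))$ for the identity of $M_n(\mathcal A)^{**}$, with $f$ normal.

The algebra $M_n(\mathcal A)$ has the CBAP. It is therefore exact, and hence locally reflexive by Kirchberg's theorem [BO, Chapters 9 and 12]. This means that the inclusion of any finite-dimensional operator system in $M_n(\mathcal A)^{**}$ is a point-weak\* limit of completely positive contractions into $M_n(\mathcal A)$.

Applying these maps to the entries of $z$ gives an $(m,2/3,\gamma)$-test whose tensor has entries in $M_n(\mathcal A)$. For large $i$, it is an $(m,1/2,\gamma)$-test for $(\mathrm{id}_{M_n}\otimes P_i)^{**}$. This again contradicts Theorem 3. ∎

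## 6. Proof of Theorem 2

We use the decomposition technique of [JRZ, Lu]. For related factorizations under QWEP, see [K, P].

Let $\mathcal A$ satisfy the hypotheses. By [JNRX] we may assume that it is not nuclear. By Casazza and Kalton [CK], the metric approximation property gives uniformly bounded finite-rank operators $S_n\to\mathrm{id}$ on $\mathcal A$ with $S_nS_k=S_{\min(n,k)}$ for $n\ne k$.

**Factorization through matrices.** Since $\mathcal A$ is QWEP, the inclusion $\mathcal A\to\mathcal A^{**}$ factors contractively through some $B(H)^{**}$ [K]. So $S_n=S_{n+1}S_n$ factors through $B(H)^{**}$ by uniformly bounded finite-rank maps.

Any factorization $vu$ through a bidual $Y^{**}$ by finite-rank maps can be replaced by one through $Y$, with almost the same norms. Indeed, local reflexivity first allows us to make $v$ weak\* continuous without changing it on the range of $u$. It then allows us to move that range into $Y$ without changing $vu$.

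Applying this twice gives a factorization through the compact operators. Compress to a large finite corner. The error has arbitrarily small norm and takes values in a fixed finite-dimensional space, so it can be absorbed in an additional matrix block. Thus $S_n=v_nu_n$, where $u_n:\mathcal A\to Y_n$ and $v_n:Y_n\to\mathcal A$ are uniformly bounded and $Y_n$ is a full matrix algebra.

Replace $u_n,v_n$ by $u_nS_{n+1},S_{n+1}v_n$, and keep only the even indices. After renumbering,
$$u_nS_k=u_n,\qquad S_kv_n=v_n\qquad(k>n).\tag{14}$$

**A basis after adding matrix blocks.** Put $\mathcal Y=(\bigoplus Y_n)_{c_0}$. Define $J_n:Y_n\to\mathcal A\oplus Y_n$ and $L_n:\mathcal A\oplus Y_n\to Y_n$ by
$$J_ny=(v_ny,(1-u_nv_n)y),\qquad L_n(a,y)=(2-u_nv_n)u_na+(1-u_nv_n)y.$$
Then $L_nJ_n=1$. Let $\Pi_n$ be the idempotent on $\mathcal A\oplus\mathcal Y$ that equals $J_nL_n$ on $\mathcal A\oplus Y_n$, the identity on $Y_j$ for $j<n$, and zero on $Y_j$ for $j>n$.

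The map $\Pi_k$ fixes $(a,0)$ whenever $S_ka=a$. Its $\mathcal A$-component is $(2S_k-S_k^2)a+(1-S_k)v_ky_k$. Together with (14), these facts give $\Pi_n\Pi_k=\Pi_k\Pi_n=\Pi_n$ for $k>n$, and $\Pi_n\to\mathrm{id}$ pointwise.

Let $\mathcal D_n$ be the range of $\Pi_{n+1}-\Pi_n$. With uniformly bounded projections,
$$\mathcal D_n\oplus J_nY_n=Y_n\oplus J_{n+1}Y_{n+1}.$$
So $\mathcal A\oplus\mathcal Y\oplus\mathcal Y$ has a finite-dimensional decomposition with blocks $J_1Y_1$ and $\mathcal D_n\oplus Y_n$, $n\ge1$. These blocks are uniformly isomorphic to $Y_1$ and $Y_n\oplus Y_{n+1}$.

Matrix units in shell order have uniformly bounded basis constants, since each initial segment is a union of at most two disjoint rectangles. Concatenating them as in [PS] gives a basis of $\mathcal A\oplus\mathcal Y\oplus\mathcal Y$.

**Absorbing the added blocks.** We show that every space $(\bigoplus M_{d_j})_{c_0}$ is isomorphic to a complemented subspace of $\mathcal A$. Applied to $c_0(\mathcal Y)$, this gives $\mathcal A\cong\mathcal A\oplus\mathcal Y\oplus\mathcal Y$ and finishes the proof.

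Since $\mathcal A$ is not of type I, it has an irreducible representation $\pi$ on a space $H$ whose image contains no nonzero compact operator. Choose a self-adjoint element whose image has infinite spectrum. Functional calculus gives pairwise orthogonal hereditary subalgebras $\mathcal A_j$ with $\pi(\mathcal A_j)\neq0$. Each acts irreducibly on the infinite-dimensional space $H_j=\overline{\pi(\mathcal A_j)H}$.

Fix a dense sequence $(a_i)$ in $\mathcal A$. By compactness, among infinitely many orthogonal copies of $\mathbb C^{d_j}$ in $H_j$ there are two whose compressions $\psi_j',\psi_j'':\mathcal A\to M_{d_j}$ differ by at most $1/j$ on $a_1,\dots,a_j$. Kadison transitivity and the Choi–Effros lifting theorem give a completely positive contraction $\phi_j:M_{d_j}\to\mathcal A_j$ with $\psi_j'\phi_j=\mathrm{id}$ and $\psi_j''\phi_j=0$.

By orthogonality, $\sum_j\phi_j$ is a contraction from $(\bigoplus M_{d_j})_{c_0}$ into $\mathcal A$. The bounded map $(\psi_j'-\psi_j'')_j$ takes values in this $c_0$-sum and is a left inverse. ∎
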